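# Change of polarization as Bridgeland wall-crossing in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bertram–Martinez and Yoshioka showed that, on a surface, changing the polarization of a Gieseker moduli space is a Bridgeland wall-crossing. We prove this on every smooth complex projective variety, for sheaves of any dimension. Any two Gieseker moduli spaces of the same class are joined by a path of Bridgeland stability conditions with finitely many walls. Every moduli space along the path is a projective moduli space of twisted semistable sheaves. The proof also gives boundedness of semistable pure sheaves, uniformly over compact sets of real polarizations.

## 1. Introduction

Let $X$ be a smooth complex projective variety. For a real ample class $H$ put
$$a_e^H(E)=\int_X H^e\operatorname{ch}(E)\operatorname{td}(X),\qquad p_E(x)=\sum_e a_e^H(E)\,\frac{x^e}{e!}.$$
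A sheaf $E$ of dimension $d\ge1$ has slope $\mu_H(E)=a^H_{d-1}(E)/a^H_d(E)$. If $E$ is pure, $\mu_H^{\max}(E)$ is the largest slope of a nonzero subsheaf. Gieseker stability is defined by $p_E/a_d^H(E)$.

### Previous results

- **Surfaces.** Matsuki and Wentworth [MW] related Gieseker moduli spaces for different polarizations through moduli of twisted semistable sheaves. Bertram and Martinez [BM], and independently Yoshioka [Y], realized this by a path of Bridgeland stability conditions.
- **Variation in higher dimension.** Walls need no longer be rational [S]. Greb, Ross and Toma [GRT] related the Gieseker moduli spaces by variation of GIT, without Bridgeland stability.
- **Stability conditions.** Li [L1] constructed them on every $X$. They have proper moduli spaces [L+] and the full support property [C]. Projectivity of these moduli spaces is posed as an open problem in [L+].
- **Comparison with Gieseker stability.** The best result I know in arbitrary dimension is due to Xu [X]. For one fixed very ample $H$, he shows that an object is Gieseker semistable if and only if it is Bridgeland semistable along the *entire tail* of a certain ray. He notes that this does not identify the semistable objects for any single stability condition, and defers that question to a sequel. For earlier asymptotic results on threefolds see [JM].
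- **Uniform boundedness.** Boundedness over compact sets of polarizations is known for torsion-free sheaves [GRT] and for pure sheaves of dimension two [PRT]. For pure sheaves of higher dimension, [PRT] proves it under restrictions on the compact set.

### New results

Let $H_0,H$ be real ample classes and let $\beta\in H^*(X,\mathbb R)$. Put $\chi_\beta(E)=\int\beta\operatorname{ch}(E)\operatorname{td}(X)$. Call a pure sheaf $E$ of dimension $d$ *$(H_0,H,\beta)$-twisted semistable* if every saturated $0\ne F\subsetneq E$ satisfies
$$\Big(\mu_{H_0}(F),\ \frac{\chi_\beta(F)}{a^H_d(F)}\Big)\le\Big(\mu_{H_0}(E),\ \frac{\chi_\beta(E)}{a^H_d(E)}\Big)$$
lexicographically. Strict inequality defines stability. For torsion-free sheaves on a surface and $\beta=1+L$, this is the $L$-twisted $H_0$-Gieseker stability of [MW, BM].

Let $\operatorname{Stab}(X)$ be the space of stability conditions with the support property for the full numerical Grothendieck group. Semistable objects of a given class are taken with phase in $(-1,1]$, which removes even shifts.

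**Theorem A.** *Let $v$ be the numerical class of a sheaf of dimension $d\geq 1$ on $X$. Let $K$ be a compact set of real ample classes and let $S\subset K$ be finite. There is a continuous map $K\to\operatorname{Stab}(X)$, $H\mapsto\sigma_H$, with the following properties.*

1. *For every $H\in K$, the $\sigma_H$-(semi)stable objects of class $v$ are exactly the $(H_0,H,\beta)$-twisted (semi)stable sheaves of class $v$, for some $H_0\in K$ and some $\beta=1+\beta_1H+\dots+\beta_{d-1}H^{d-1}$.*
2. *For $H\in S$ they are exactly the $H$-Gieseker (semi)stable sheaves, with the same Jordan–Hölder filtrations.*
3. *They depend only on the signs at $H$ of finitely many polynomials on $N^1(X)_{\mathbb R}$.*
4. *For every $H\in K$, the good moduli space $M_{\sigma_H}(v)$ exists and is a projective scheme.*

**Corollary B.** *For any two polarizations $H',H''$ there are a path $\gamma:[0,1]\to\operatorname{Stab}(X)$ and rational numbers $0=s_0<\dots<s_n=1$ such that:*

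- *$M_{\gamma_0}(v)$ and $M_{\gamma_1}(v)$ are the Gieseker moduli spaces $M_{H'}(v)$ and $M_{H''}(v)$;*
- *every $M_{\gamma_s}(v)$ is a projective moduli space of twisted semistable sheaves;*
- *$M_{\gamma_s}(v)$ is constant on each $(s_i,s_{i+1})$ and maps naturally to the moduli spaces at both endpoints.*

To deduce this, take $K=[H',H'']$ and $S=\{H',H''\}$, and reparametrize. The maps exist because semistability is a closed condition on the stability condition.

**Theorem C.** *Let $v,K$ be as above and let $R\in\mathbb R$. The pure sheaves $E$ of class $v$ with $\mu_H^{\max}(E)\le R$ for some $H\in K$ form a bounded family.*

Corollary B extends the main theorem of [BM] to all dimensions. Even for $K=\{H\}$, Theorem A gives a single stability condition whose moduli space is $M_H(v)$. Our stability conditions differ from those on Xu's rays, and we make no claim about those rays.

**Method.** We multiply central charges of Li's type by factors $1+T_jH$ with $|T_1|\gg|T_2|\gg\cdots$. This is the classical Hermite–Poulain operation on polynomials, and it is suggested by Li's interlacing picture [L2]. Each factor carries a quadratic inequality, in the spirit of Liu [Liu]. Convexity of mass gives a lower bound for mass that replaces integrality when $H$ is irrational. Together these allow an induction on multiplicity along a path, of the kind used in [BMS].

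## 2. Tools

We write $\mathcal P$ for the slicing, $\phi^\pm$ for the extreme phases and $m$ for the mass. The *stable factors* of an object are the Jordan–Hölder factors of its Harder–Narasimhan (HN) factors. For a fixed object, $\phi^\pm$ and $m$ are continuous in the stability condition, and stability is open [B, BMS].

Let $\Gamma$ be an elliptic curve and let $A=\Gamma^N$. Let $f_j$ be the class of a fibre of the $j$-th projection to $\Gamma$. Stability conditions on $A$ are taken with respect to the lattice of the numbers $\int\operatorname{ch}(E)\prod_{j\in J}f_j$, $J\subset\{1,\dots,N\}$. We use the following known results.

**(T1)** There is a stability condition on $A$ with central charge $-\int e^{-i\sum f_j}\operatorname{ch}$ in which points have phase $1$. In any stability condition on $A$, all points are stable of one phase. That phase and the central charge determine the stability condition. These results of Liu, Fu–Li–Zhao and Li–Macrì–Perry–Stellari–Zhao are stated in [L1, Theorems 5.1, 5.2].

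**(T2)** For any stability condition on $A$ and any fibre $D$, we have $\phi^+(E(-D))\le\phi^+(E)$ and $\phi^-(E(D))\ge\phi^-(E)$ [L1, Lemmas 2.2, 2.3].

**(T3)** Let $g:V\to V'$ be a finite morphism of smooth projective varieties.

- If $g_*\mathcal O_V\otimes\mathcal P(\phi)\subset\mathcal P(\ge\phi)$ for all $\phi$, a stability condition on $V'$ induces one on $V$, with charge $Z\circ g_*$ and slices $\{E:g_*E\in\mathcal P(\phi)\}$.
- If $g$ is surjective and $g^*g_*\mathcal P(\phi)\subset\mathcal P(\le\phi)$ for all $\phi$, a stability condition on $V$ induces one on $V'$ in the same way through $g^*$.

See [P, Corollary 2.2.2] and [L1, Proposition 3.4]. Both constructions preserve HN filtrations, and hence continuity of families.

**(T4)** Let $\rho:\Gamma^n\to\mathbb P^n$ be the quotient by $W=(\mathbb Z/2)^n\rtimes S_n$. The Fourier–Mukai kernel of $\rho^*\rho_*$ has a filtration whose factors give functors $E\mapsto w^*E(-D)$, with $w\in W$ and $D$ a sum of fibres [L1, §§4, 6]. The same therefore holds for products of such maps.

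**(T5)** Suppose $\sigma$ has the support property for a quadratic form $Q$. A path of central charges starting at $Z_\sigma$, on whose kernels $Q$ is negative definite, lifts to stability conditions with the support property for $Q$ [BMS, Proposition A.5].

**(T6)** Let $\sigma\in\operatorname{Stab}(X)$. Suppose that for every object $G$ there is $C_G$ with $\dim\operatorname{Hom}(G,E)\le C_G\,m(E)$ for all $E$. Then the semistable objects of a fixed class and phase have a proper good moduli space. Its closed points are the S-equivalence classes [HLR, Theorem 2.35, Proposition 2.41].

Standard facts on sheaves are taken from [HL].

**Lemma 2.1.** *Let $\sigma_s$, $s\in[a,b]$, be a continuous path with $C^1$ central charges, and let $E\neq0$.*

1. *Let $f,g$ be continuous, and suppose $\operatorname{Re}(\dot Z_s(F)/Z_s(F))\in[f(s),g(s)]$ for all $\sigma_s$-semistable $F$. Then the increment of $\log m_s(E)$ lies in $[\int f,\int g]$. The same holds with $\operatorname{Im}$ and $\pi\phi_s^-(E)$.*
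2. *If $Z_s$ is affine in $s$, then $m_s(E)$ is convex. If the $F_i$ are the $\sigma_a$-stable factors of $E$, then*
$$m_s(E)\ge m_a(E)+(s-a)\sum_i|Z_a(F_i)|\operatorname{Re}\frac{\dot Z(F_i)}{Z_a(F_i)}.$$

*Proof.* Let $E_i$ be the HN factors at $s_0$. For $s$ near $s_0$ their ranges of phases stay disjoint. Hence
$$m_s(E)=\sum m_s(E_i)\ge\sum|Z_s(E_i)|,$$
with equality at $s_0$. Likewise, let $F$ be a stable quotient of the last $E_i$, of the same phase. It stays stable near $s_0$ and receives a nonzero map from $E$. So $\phi^-_s(E)\le\phi_s(F)$, with equality at $s_0$. Comparing Dini derivatives gives (1).

In (2), the continuous function $m_s(E)$ is locally touched from below at every point by a convex function. It is therefore convex, and it lies above the tangent line at $a$ of the touching function. The summand in (2) is additive on each $\mathcal P(\phi)$, so HN factors may be replaced by stable factors. ∎

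## 3. The stability conditions

Call $u\in\mathbb C[f_1,\dots,f_N]/(f_j^2)$ with constant term $1$ *admissible* if $Z_u=-\int u\operatorname{ch}$ is the charge of a stability condition $\sigma_u$ on $A$ with points of phase $1$. By (T1) and Bridgeland's deformation theorem, admissibility is open, and $\sigma_u$ is unique and continuous in $u$. For a divisor class $D$, we write $Z(DE)$ for the value of $Z$ on $D\operatorname{ch}(E)$.

**Lemma 3.1.** *Let $u$ be admissible, $Z=Z_u$, and $D=\sum D_jf_j$ with all $D_j\ge0$. Put $Q(E)=\operatorname{Im}\big(Z(DE)\overline{Z(E)}\big)$.*

1. *If $E\in\mathcal P(\phi)$ and $D'$ is a fibre, then $E\otimes\mathcal O_{D'}\in\mathcal P([\phi,\phi+1])$. Hence $Q(E)\ge0$.*
2. *If $\operatorname{Im}T<0$, then $u(1+TD)$ is admissible, and $Q\ge0$ on its semistable objects.*
3. *Let $\gamma$ range over a compact set of classes with constant term $1$, and $D$ over a compact set with all $D_j>0$. Then $\gamma e^{-iaD}$ is admissible for all large $a$, uniformly in $\gamma$ and $D$.*

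*Proof.* (1) The object $E\otimes\mathcal O_{D'}$ is the cone of both $E(-D')\to E$ and $E\to E(D')$. Apply (T2). Its Chern character is $D'\operatorname{ch}(E)$, and $Q$ is linear in $D$.

(2) Let $Q_0$ be a support form for $\sigma_u$. Put $Z_s=Z+sTZ(D\,\cdot)$ for $s\in[0,1]$. On $\ker Z_s$ we have
$$Q(\xi)=s\operatorname{Im}T\,|Z(D\xi)|^2\le0.$$
Equality forces $Z(\xi)=0$, and then $Q_0(\xi)<0$ unless $\xi=0$. By compactness, $Q+\varepsilon Q_0$ is negative definite on all these kernels for every small $\varepsilon>0$. By (1) it is a support form for $\sigma_u$. Apply (T5) and let $\varepsilon\to0$.

(3) Let $g$ be the isogeny that multiplies the $j$-th factor by $n_j$, so that $g^*f_j=n_j^2f_j$. The sheaf $g_*\mathcal O_A$ is a sum of elements of $\operatorname{Pic}^0(A)$, which fix every $\sigma_u$ by (T1). By (T3), $g^*$ therefore preserves admissibility. For $n_j=\lfloor\sqrt{aD_j}\rfloor$, the class $(g^*)^{-1}(\gamma e^{-iaD})$ tends uniformly to the admissible class $e^{-i\sum f_j}$. ∎

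### The ambient space

Choose very ample classes $h_1,\dots,h_r$ on $X$ whose cone contains $K$ in its interior. They embed $X$ in $\mathbf P=\prod\mathbb P^{N_i}$. Put $N=\sum N_i$, $h=\sum h_i$ and $\mathcal O(1)=\mathcal O_{\mathbf P}(h)$.

For small $\varepsilon>0$, the set $K-\varepsilon h$ lies in this cone. Triangulating the cone, we lift $K$ continuously to classes $\sum s_ih_i$ on $\mathbf P$ with all $s_i>0$. Until §8 we work on $\mathbf P$, with this lift of $K$ and the push-forward of $v$. We usually omit $H$ from $a_e^H$ and $\mu_H$.

For §8, fix smooth successive sections $X=X_n\supset\dots\supset X_0$ by members of $|h|$. Since $\operatorname{Ext}^{N+1}$ vanishes between sheaves on $\mathbf P$, each $\mathcal O_{X_i}$ is a direct summand of a truncated resolution
$$[\mathcal F_N\to\dots\to\mathcal F_1\to\mathcal O_{\mathbf P}].\tag{3.1}$$
Here the $\mathcal F_j$ are sums of line bundles $\mathcal O(-k)$ with $0\le k\le k_1$, for some $k_1\geq1$.

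Let $\rho:A=\Gamma^N\to\mathbf P$ be the product of the maps in (T4). By Lemma 3.1(3), fix $z=-ia$ such that $\rho^*(\operatorname{td}(\mathbf P)e^{-sh}e^{zH})$ is admissible for all $H\in K$ and $s\in[0,k_1]$.

Let $T_1,\dots,T_{N+1}$ each be zero or in the open lower half-plane. Apply Lemma 3.1(2) repeatedly with $D=\rho^*H$. The resulting stability condition is invariant under the Galois group of $\rho$ by (T1). It descends to $\mathbf P$ by (T2)–(T4). After rescaling we obtain stability conditions on $\mathbf P$, continuous in $(H,T)$, with
$$Z(E)=-\int_{\mathbf P}\operatorname{ch}(E)\operatorname{td}(\mathbf P)\,e^{zH}\prod_{j=1}^{N+1}(1+T_jH).$$
Points are semistable of phase $1$.

Let $Z^j$ be the charge obtained by setting $T_j=0$. By uniqueness, any factor can be regarded as the last one added. So every semistable $F$ satisfies
$$\operatorname{Im}\big(Z^j(HF)\overline{Z^j(F)}\big)\ge0\qquad\text{for all }j.\tag{3.2}$$

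### Conventions

Put $\theta=\pi/(4N)$ and $\eta=ie^{-i\theta}$. Take $T_j=t_je^{-i\theta}$ with $t_j\geq0$, and call the stability condition $\sigma_{H,t}$. For $t_j>0$, substituting $Z^j(HF)=(Z(F)-Z^j(F))/T_j$ in (3.2) gives
$$\operatorname{Re}\Big(\eta\frac{Z^j(F)}{Z(F)}\Big)\ge\sin\theta\,\Big|\frac{Z^j(F)}{Z(F)}\Big|^2,\qquad\text{and hence}\qquad |Z^j(F)|\le\frac{|Z(F)|}{\sin\theta}.\tag{3.3}$$

Put $\Pi_e=t_1\cdots t_e$. For $M\ge3$ let
$$U(M)=\{t:\ t_{N+1}\ge M,\ \ t_j\ge t_{j+1}^M\text{ for }j\le N\}.$$
"For $M\gg0$" means for all $H\in K$ and all $t\in U(M)$, once $M$ is large. The symbol $o(1)$ refers to $M\to\infty$, uniformly in $H$ and $t$. Constants $C$ depend on the fixed data of a statement, but not on $H$, $t$ or the object.

Write $Z=-\sum_{e\le N} c_ea_e$ and $Z^j=-\sum_{e\le N} c_e^ja_e$. Expanding the products gives
$$c_e=e^{-ie\theta}\Pi_e(1+o(1)),\qquad c_e^j=c_e(1+o(1))\ \ (e<j),\qquad |c^j_e|\le C\,\frac{\Pi_{e+1}}{t_j}\ \ (e\ge j).\tag{3.4}$$

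The *dimension* of a complex is that of its support. Note that $a_e(E)=0$ for $e>\dim E$. There is $\epsilon_0>0$ such that $a_d(G)\ge\epsilon_0$ for all $H\in K$, all $d$, and every sheaf $G$ of dimension $d$.

## 4. Four estimates

**Lemma 4.1.** *For $t\in U(3)$, any class $\xi$ and $0\le e\le N$,*
$$\Pi_e|a_e(\xi)|\le C\Big(\max_{j\le e+1}|Z^j(\xi)|+t_{e+1}^{-1/2}\max_j|Z^j(\xi)|\Big).$$

*Proof.* Lagrange interpolation at the points $-1/T_j$ gives
$$x^e=\sum_j(-T_j)^{-e}\prod_{l\ne j}\frac{1+T_lx}{1-t_l/t_j}.$$
Put $b_e=\int\operatorname{ch}(\xi)\operatorname{td}(\mathbf P)e^{zH}H^e$. Then
$$\Pi_e|b_e|\le2^N\sum_j\frac{\Pi_e\,t_j^{\,j-1-e}}{\Pi_{j-1}}|Z^j(\xi)|.$$
The fraction is at most $1$ for $j\le e+1$. For $j>e+1$ it is at most $t_j/t_{e+1}\le t_{e+1}^{-1/2}$. Finally, $a_e=\sum_k(-z)^kb_{e+k}/k!$, and $\Pi_e\le\Pi_{e+k}/t_{e+1}$ for $k\ge1$. ∎

For an object $E$ with stable factors $F_i$, define
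$$\Delta_j(E)=\sum_i|Z(F_i)|\operatorname{Re}\Big(\eta\frac{Z^j(F_i)}{Z(F_i)}\Big).$$
By (3.3), every summand is nonnegative and
$$\sin\theta\,|Z^j(F_i)|^2\le m(E)\,\Delta_j(E).\tag{4.1}$$

**Lemma 4.2.** *Fix $H$, and let $m_t$ be the mass for $\sigma_{H,t}$.*

1. *If $0\le t\le t'$ coordinatewise, then $m_t\le Cm_{t'}$. If the coordinates that change are positive, then also $m_{t'}\le Cm_t\prod t_j'/t_j$, the product being over those coordinates.*
2. *If $E$ is semistable, then $\Delta_j(E)\le|Z^j(E)|$. For any $E$ we have $\Delta_j(E)\le m^j(E)$, where $m^j$ is the mass with $t_j$ replaced by $0$.*

*Proof.* (1) For semistable $F$ put $u=\partial_{T_j}Z(F)/Z(F)$. By (3.2), $\operatorname{Im}u\ge|\operatorname{Im}T_j|\,|u|^2$. Along $T_j=-iy$, the derivative of $\log|Z(F)|$ in $y$ therefore lies in $[0,1/y]$. Along a circular arc from argument $-\theta$ to $-\pi/2$, its angular derivative has absolute value at most $1/\sin\theta$. Apply Lemma 2.1(1), one coordinate at a time.

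(2) The first claim follows from additivity on $\mathcal P(\phi)$. For the second, take $s\ge0$. The charge $Z+s\eta Z^j$ is $1+s\eta$ times the charge with parameter
$$\frac{T_j}{1+s\eta}=\frac{t_j}{e^{i\theta}+is},$$
which lies in the lower half-plane. So these charges lift to a path of stability conditions. Its mass $f(s)$ satisfies $f(s)/s\to m^j(E)$ as $s\to\infty$. Lemma 2.1(2) gives $f(s)\ge s\Delta_j(E)$. ∎

The next lemma has counterparts for Li's stability conditions in [L+, X].

**Lemma 4.3.**

1. *$\mathcal P(>0)\subset D^{\le0}$, and every sheaf has $\phi^+\le1$.*
2. *For $M\gg0$, a given bounded family of sheaves lies in $\mathcal P((\frac12,1])$. Its members then satisfy $m\le\sqrt2\,|Z|$.*
3. *For fixed $t$ there is $k_0$ such that $H^i(E(k))=0$ whenever $i\ge1$, $k\ge k_0$, and $\phi^-_{H,t}(E)>\frac14$ for some $H\in K$.*

*Proof.* (1) If the top cohomology sheaf of $E$ is in degree $q$, then $E$ has a nonzero map to some $\mathcal O_x[-q]$. So $\phi^-(E)\le1-q$. In particular, objects of $\mathcal P(>1)$ lie in $D^{\le-1}$ and have no nonzero map to a sheaf.

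For (2) and (3), let $L$ be the pull-back to $A$ of a line bundle on $\mathbf P$. Let $L_r$ be its restriction to $\Gamma^r\times\{0\}^{N-r}$. It is obtained from a point by a partial Poincaré transform followed by tensoring with $L$. These equivalences act on our lattice, so $L_r$ is stable by (T1). By Lemma 3.1(1),
$$\phi(L_{r-1})-\phi(L_r)\in[0,1],\qquad \phi(L_0)=1.$$
Thus the phases are determined by the arguments of the central charges.

(2) For fixed $L$ we have $\arg Z(L_r)=\pi-r\theta+o(1)$ by (3.4). Hence $\phi(L)=\frac34+o(1)$. The members of a bounded family are summands of truncated left resolutions by sums of finitely many fixed line bundles. So they have $\phi^->\frac12$.

(3) Fix $t$ and let $L=\rho^*\omega_{\mathbf P}(-k)$. Then $-Z(L_r)/(-k)^r$ tends to a positive number as $k\to\infty$, uniformly in $H$. So the phase of $\omega_{\mathbf P}(-k)$ tends to $1-N$. For large $k$ and $i\ge1$ we get $\operatorname{Hom}(E,\omega_{\mathbf P}(-k)[N-i])=0$. Apply Serre duality. ∎

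**Lemma 4.4 (mass detects dimension).** *There is $c>0$ such that $m_{H,t}(E)\ge c\,\Pi_{\dim E}$ for all $E\ne0$, $H\in K$ and $t\in[1,\infty)^{N+1}$.*

*Proof.* Fix $E$ and $H$. Put $d=\dim E$ and $a=\sum_qa_d(\mathcal H^qE)\ge\epsilon_0$. Choose $\tau^{(k)}\in\mathbb R^d$ with $\tau^{(k)}_d\ge k$ and $\tau_j^{(k)}\ge(\tau^{(k)}_{j+1})^k$. For $s=(s_{d+1},\dots,s_{N+1})\in[1,\infty)^{N+1-d}$ define
$$g(s)=\limsup_{k\to\infty}\frac{m_{(\tau^{(k)},s)}(E)}{\tau^{(k)}_1\cdots\tau^{(k)}_d}.$$

Choose $M$ so that Lemma 4.3(2) applies to the sheaves $\mathcal H^qE$. Call $s$ *far* if it satisfies those inequalities of $U(M)$ that involve only its coordinates. For far $s$ and large $k$ we have $m(E)=\sum_q m(\mathcal H^qE)$. Hence $a\le g(s)\le\sqrt2\,a$ for far $s$.

Every $s$ is dominated by a far point, so $g$ is bounded by Lemma 4.2(1). It is convex in each variable by Lemma 2.1(2). A bounded convex function on $[1,\infty)$ is nonincreasing. Therefore $g\ge a$ everywhere.

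The second part of Lemma 4.2(1) now gives $a\le g(t_{d+1},\dots,t_{N+1})\le Cm_t(E)/\Pi_d$. ∎

## 5. Small semistable objects are sheaves

Let $0<\alpha\le\frac12$. An object $F$ of dimension $d$ is *$\alpha$-small* at $(H,t)$ if
$$|a_e(F)|\le t_{e+1}^{1-\alpha}\qquad\text{for all }e<d.$$
By (3.4), such an object has $Z(F)=-c_d(a_d(F)+o(1))$. Put $\epsilon_1=\min(c/2,\epsilon_0)$. If $F$ is also semistable and $M\gg0$, Lemma 4.4 gives
$$|a_d(F)|\ge\epsilon_1,\qquad \phi(F)\in1-d\theta/\pi+o(1)+\mathbb Z.\tag{5.1}$$

We record two comparisons. First, let $F,F'$ be $\alpha$-small of dimension $d\ge1$, both with $a_d\ge\epsilon_1$. Put $\mu=a_{d-1}/a_d$. Then
$$Z(F)=-c_da_d(F)\Big(1+\frac{c_{d-1}}{c_d}\mu(F)+o(1/t_d)\Big),$$
and the middle term is $o(1)$. Consequently
$$\operatorname{Im}\frac{Z(F)}{Z(F')}=\frac{a_d(F)\sin\theta}{a_d(F')\,t_d}\Big((1+o(1))\big(\mu(F)-\mu(F')\big)+o(1)\Big).\tag{5.2}$$

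Second, fix $H$ and nonzero sheaves $F,E$ with $\dim F\le\dim E=d$. For $M$ large in terms of $H$ and their classes,
$$\operatorname{sign}\operatorname{Im}\frac{Z(F)}{Z(E)}=\operatorname{sign}\big(a_d(E)p_F(x)-a_d(F)p_E(x)\big)\qquad(x\gg0).\tag{5.3}$$
To see this, apply (3.4) to the class $a_d(E)[F]-a_d(F)[E]$. Its top nonzero coefficient, if there is one, has index $e<d$, and $\sin((d-e)\theta)>0$.

From now on $d\ge1$.

**Lemma 5.1.** *Fix $\alpha$ and $R$. For $M\gg0$ the following hold.*

1. *Suppose $m(E)\le R\,\Pi_d$ and $\Delta_j(E)\le R\,\Pi_dt_j^{-\alpha}$ for all $j\le d$. Then the stable factors of $E$ are $\alpha/4$-small of dimension at most $d$.*
2. *Suppose $E$ is semistable and $\alpha$-small of dimension $d$, with $|a_d(E)|\le R$. Then its stable factors are $\alpha/4$-small of dimension $d$, and their coefficients $a_d$ have the sign of $a_d(E)$.*

*Proof.* (1) Let $F$ be a stable factor. Lemma 4.4 gives $\dim F\le d$. By (3.3), $|Z^j(F)|\le C\Pi_d$ for all $j$. By (4.1), $|Z^j(F)|\le C\Pi_dt_j^{-\alpha/2}$ for $j\le d$. For $e<d$, Lemma 4.1 then gives
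$$|a_e(F)|\le C\,t_{e+1}^{1-\alpha/2}\,t_{e+2}\cdots t_d\le t_{e+1}^{1-\alpha/4}.$$

(2) We have $m(E)\le C\Pi_d$. For $j\le d$, (3.4) gives
$$|Z^j(E)|\le C\Pi_d\Big(\sum_{e<j}t_{e+1}^{-\alpha}+\sum_{j\le e\le d}\frac{t_{e+1}}{t_j}\Big)\le C\Pi_dt_j^{-\alpha}.$$
So (1) applies, by Lemma 4.2(2). The factors have the same phase as $E$. By (5.1) their dimension is $d$, and comparing central charges gives the sign. ∎

**Proposition 5.2.** *Fix $\alpha$ and $R$. For $M\gg0$, every semistable $\alpha$-small object $E$ of dimension $d$ with $|a_d(E)|\le R$ is a shift of a pure sheaf $G$. Moreover,*
$$\phi(G)=1-d\theta/\pi+o(1),\qquad \mu^{\max}(G)\le\mu(G)+o(1).$$

*Proof.* We induct, for all $\alpha$ at once, on an integer $n$ with $|a_d(E)|<n\epsilon_1$. The case $n=1$ is vacuous by (5.1).

Keep $H$ fixed and consider the path $t_j(s)=t_j^{\,s^{N+2-j}}$ for $s\ge1$. Then $t(s)\in U(Ms)$, and $E$ stays $\alpha$-small along the path. While $E$ stays semistable, the integer in (5.1) is constant, by continuity.

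Suppose $E$ is stable for all $s$. For large $s$, all its cohomology sheaves lie in $\mathcal P((\frac12,1])$ by Lemma 4.3(2). Semistability forces all but one of them to vanish, so $E=G[k]$. Any fixed short exact sequence of sheaves is exact in $\mathcal P((0,1])$ for large $s$. By (5.3), $G$ is therefore pure and Gieseker semistable. All the assertions follow.

Otherwise there is a first $s\geq1$ at which $E$ is strictly semistable. By Lemma 5.1(2) and (5.1), its stable factors there are $\alpha/4$-small of dimension $d$, with $|a_d|<(n-1)\epsilon_1$. By induction they are shifts $G_i[k_i]$ of pure sheaves, each $G_i$ having phase $1-d\theta/\pi+o(1)$. The factors have equal phases, so all the $k_i$ equal some $k$.

Thus $G=E[-k]$ is an iterated extension of the $G_i$, and so it is a pure sheaf. By (5.2), $\mu(G_i)=\mu(G)+o(1)$. Finally, $\mu^{\max}(G)\le\max_i\mu^{\max}(G_i)\le\mu(G)+o(1)$. ∎

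The next statement is an analogue, uniform in $H$, of Xu's saturation theorem [X].

**Proposition 5.3.** *Let $\mathfrak B$ be a bounded family of pure sheaves of dimension $d$. For $M\gg0$, the stable factors $F_1,F_2,\dots$ of any $E\in\mathfrak B$ are $\frac18$-small pure sheaves of dimension $d$. In particular, they come from a filtration by saturated subsheaves. Moreover,*
$$\mu^{\max}(F_i)\le\mu(F_1)+o(1)\le\mu^{\max}(E)+o(1).$$

*Proof.* By Lemma 4.3(2), $E\in\mathcal P((\frac12,1])$ and $m(E)\le C\Pi_d$. In particular, the mass is uniformly bounded at one fixed value of $t$. For $j\le d$, Lemma 4.2 therefore gives
$$\Delta_j(E)\le m^j(E)\le C\,\Pi_{N+1}/t_j\le \Pi_d\,t_j^{-1/2}.$$
By Lemma 5.1(1), the factors are $\frac18$-small of dimension at most $d$.

If some factor had smaller dimension, then by (5.1) so would $F_1$, which has the largest phase. Lemma 4.3(1) and purity would give $\operatorname{Hom}(F_1,E)=\operatorname{Hom}(\mathcal H^0F_1,E)=0$, which is false.

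So all factors have dimension $d$, and the mass bound bounds their coefficients $a_d$. By Proposition 5.2 they are pure sheaves, with no shift because their phases lie in $(\frac12,1]$. The slope bounds follow from Proposition 5.2, (5.2) and $F_1\subset E$. ∎

## 6. Uniform boundedness

Let $-1\le e\le d-1$ and $H\in K$. Call a pure sheaf $G$ of dimension $d$ *$(e,R)$-bounded* if $\mu^{\max}(G)\le R$ and $|a_i(G)|\le R$ for all $i>e$.

**Proposition 6.1.** *For every $R$ the following hold, with constants independent of $H\in K$.*

- *$B(e)$, for $0\le e\le d-1$: the coefficient $a_e$ is bounded above on $(e,R)$-bounded sheaves.*
- *$B(-1)$: for $M\gg0$, all $(-1,R)$-bounded sheaves lie in $\mathcal P_{H,t}((\frac12,1])$.*

*Proof.* $B(d-1)$ is immediate. Let $e\le d-2$, and assume $B(i)$ for all $i>e$. We first note a consequence.

$(*)$ *If an $(e,R)$-bounded sheaf has a filtration whose factors are pure of dimension $d$ with $\mu^{\max}\le R+1$, then these factors are $(e,R_1)$-bounded, where $R_1$ depends only on $R$.*

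Indeed, there are at most $R/\epsilon_0$ factors, each with $a_d\le R$. Descend on $i>e$. Statement $B(i)$ bounds $a_i$ of each factor from above, and the bound on the sum then bounds it from below.

Now take $M$ large in terms of $R$, with $M^{1/2}\ge R_1$, and fix $t^*\in U(M)$. Let $G$ be $(e,R)$-bounded. Apply Proposition 5.3 to the single sheaf $G$. This gives $t'\in U(M)$ with $t'\ge t^*$, depending on $G$, at which the stable factors of $G$ are $\frac18$-small pure sheaves with $\mu^{\max}\le R+\frac12$. Put
$$t''=(t'_1,\dots,t'_{e+1},t^*_{e+2},\dots,t^*_{N+1})\in U(M).$$
Join $t'$ to $t''$ by a segment in logarithmic coordinates. It lies in $U(M)$.

Along this segment we maintain a filtration of $G$ with stable factors, not necessarily ordered by phase. Whenever a factor becomes strictly semistable, we replace it by its Jordan–Hölder factors. We claim that all factors remain small pure sheaves of dimension $d$ with $\mu^{\max}\le R+1$.

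- Between replacements, smallness persists. For $i\le e$, the number $t_{i+1}$ is constant. For $i>e$, $(*)$ gives $|a_i|\le R_1\le M^{1/2}$.
- At a replacement, Lemma 5.1(2), Proposition 5.2 and (5.2) apply. The new factors are pure sheaves of dimension $d$. The exponent of smallness is divided by $4$, and the bound on $\mu^{\max}$ grows by $o(1)$.

There are at most $R/\epsilon_0$ replacements, so one $M$ depending only on $R$ suffices. This proves the claim.

At $t''$, therefore, $G$ is an iterated extension of small, semistable, $(e,R_1)$-bounded sheaves $F$ of phase $1-d\theta/\pi+o(1)$. If $e=-1$, then $t''=t^*$, and $B(-1)$ follows.

If $e\ge0$, then (3.4) gives
$$Z^{e+1}(F)=-c_e^{e+1}\big(a_e(F)+O(1)\big).$$
Here the terms with $i<e$ are controlled by smallness, and those with $i>e$ by $R_1$ and $t^*$. So the error is bounded in terms of $R$ alone.

If $a_e(F)$ were very large, the argument of $\eta Z^{e+1}(F)/Z(F)$ would be within $\theta/2$ of $\frac\pi2+(d-e-1)\theta$. Since $d-e-1\ge1$, its real part would be negative, contradicting (3.3). Summing the resulting bounds on $a_e(F)$ proves $B(e)$. ∎

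**Proof of Theorem C.** By $B(-1)$ and Lemma 4.3(3), the sheaves that are $(-1,R)$-bounded for some $H\in K$ have uniformly bounded Castelnuovo–Mumford regularity. After enlarging $R$, this applies to the sheaves in Theorem C. Their Hilbert polynomial with respect to $h$ is fixed, so they form a bounded family. ∎

## 7. The semistable objects of class $v$

Let $\mathfrak B$ be the family of pure sheaves of class $v$ with $\mu_H^{\max}\le\mu_H(v)+1$ for some $H\in K$. It is bounded by §6.

The saturated subsheaves $F\subset E\in\mathfrak B$ with $\mu_H(F)\ge\mu_H(v)-1$ for some $H\in K$ also form a bounded family. Indeed, Proposition 5.3 at one fixed $t$ bounds $\mu_H^{\max}(E)$ for all $H\in K$ and $E\in\mathfrak B$. Hence $\mu_H^{\max}(F)$ and $\mu_H^{\max}(E/F)$ are bounded. By $(*)$, $F$ is $(-1,R)$-bounded for a fixed $R$, so its regularity is bounded. Thus $F(k)$ is generated by a subspace of $H^0(E(k))$ for a fixed $k$.

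Let $\mathfrak F$ be any bounded family of nonzero saturated subsheaves of members of $\mathfrak B$ that contains all these $F$. We specify it in §9. It has finitely many classes. Put
$$\vartheta(F)=\vartheta_{H,t}(F)=\operatorname{Im}\frac{Z(F)}{Z(v)}.$$

**Proposition 7.1.** *For $M\gg0$, an object $E$ of class $v$ is $\sigma_{H,t}$-semistable if and only if $E\in\mathfrak B$ and $\vartheta(F)\le0$ for all saturated $F\subset E$ in $\mathfrak F$. Its nonzero subobjects in $\mathcal P(\phi(E))$ are then exactly those $F$ with $\vartheta(F)=0$.*

*Proof.* Let $E$ be semistable. Since $a_d(v)>0$, we have $\dim E\ge d$. Since $m(E)=|Z(v)|\le C\Pi_d$, Lemma 4.4 gives $\dim E=d$. The class is fixed, so $E$ is $\frac12$-small. By Proposition 5.2, $E$ is a shift of a pure sheaf. The shift is even because $a_d(v)>0$, and so it is zero by our phase convention. The slope bound of Proposition 5.2 gives $E\in\mathfrak B$.

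By Lemma 4.3(2), the sequences $0\to F\to E\to E/F\to0$ with $F\in\mathfrak F$ are exact in $\mathcal P((0,1])$. So $\vartheta(F)\le0$, with equality exactly when $F$ is a subobject in $\mathcal P(\phi(E))$. Every nonzero subobject in $\mathcal P(\phi(E))$ occurs in a Jordan–Hölder filtration. By Proposition 5.3 and (5.2), it is a saturated subsheaf of slope $\mu(v)+o(1)$, and so it lies in $\mathfrak F$.

Conversely, suppose $E\in\mathfrak B$ is not semistable. By Proposition 5.3, its first stable factor $F_1$ is a saturated subsheaf with $\mu(F_1)\ge\mu(v)-o(1)$. Hence $F_1\in\mathfrak F$ and $\vartheta(F_1)>0$. ∎

On classes of dimension at most $d$, write $\vartheta=\sum_{e\le d}\nu_ea_e$, where $\nu_e=\operatorname{Im}(-c_e/Z(v))$. By (3.4) and $\vartheta(v)=0$,
$$\nu_e=\frac{\Pi_e}{\Pi_d}\cdot\frac{\sin((d-e)\theta)+o(1)}{a_d(v)}>0\quad(e<d),\qquad \frac{\nu_d}{\nu_{d-1}}=-\mu(v)+o(1).\tag{7.1}$$
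With $\beta=\sum_{e<d}(\nu_e/\nu_0)H^e$ we obtain
$$\vartheta(F)=\nu_0\Big(\chi_\beta(F)-\frac{a_d(F)}{a_d(v)}\chi_\beta(v)\Big).\tag{7.2}$$

## 8. Restriction to $X$

**Proposition 8.1.** *For $M\gg0$, $\sigma_{H,t}$ induces a stability condition in $\operatorname{Stab}(X)$. It is continuous in $H$ and satisfies the hypothesis of (T6).*

*Proof.* For $s\in[0,k_1]$, let $\sigma_s$ be constructed as in §3 with $\operatorname{td}(\mathbf P)e^{-sh}$ in place of $\operatorname{td}(\mathbf P)$. By (T1), for integers $k\in[0,k_1]$, the $\sigma_k$-phases and mass of $E$ are the $\sigma_0$-phases and mass of $E(-k)$.

Inequality (3.3) and Lemma 4.1 apply unchanged to $\sigma_s$, with the correspondingly twisted $a_e$. For $\sigma_s$-semistable $F$ they give
$$|Z_s(HF)|\le C\sum_e\Pi_e|a_{e+1}(F)|\le C|Z_s(F)|/M.$$
Since $CH-h$ has nonnegative coefficients, Lemma 3.1(1) gives
$$0\le\operatorname{Im}\frac{Z_s(hF)}{Z_s(F)}\le C\operatorname{Im}\frac{Z_s(HF)}{Z_s(F)}=o(1).$$
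By Lemma 2.1(1), $\phi^-(E(-k))\ge\phi^-(E)-1$ for $0\le k\le k_1$. By (3.1) and (T3), $\sigma_{H,t}$ induces a stability condition on each $X_r$ with $r\geq1$.

Next we show by induction on $r$ that
$$\sum_ih^i(E)\le C\,m(E)\qquad\text{for all }E\in D^b(X_r).\tag{8.1}$$
Here $C$ may depend on $(H,t)$. The case $r=0$ is clear. For $r\ge1$ we may assume that $E$ is semistable with phase in $(\frac14,\frac54]$. Then $h^i(E)=0$ for $i<0$, because $\phi(\mathcal O_{\mathbf P})>\frac12$. By Lemma 4.3(3) and the restriction triangles,
$$\sum_{i\ge1}h^i(E)\le\sum_{k=1}^{k_0}\sum_ih^i\big(E(k)|_{X_{r-1}}\big).$$
Mass is subadditive on triangles [I]. Twisting by $\mathcal O(\pm1)$ changes it by a bounded factor, since $\sigma_0$ and $\sigma_1$ are joined by a path. By induction, the right-hand side is therefore at most $Cm(E)$. Finally, $|\chi(E)|\le C|Z(E)|$ by the support property on $\mathbf P$. This bounds $h^0(E)$ and proves (8.1).

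The objects $G$ that admit a bound $\sum_i\dim\operatorname{Hom}(G,E[i])\le C_Gm(E)$ form a thick subcategory. It contains every $\mathcal O_X(k)$, so it is all of $D^b(X)$. In particular, $|\chi(G,E)|\le C_G|Z(E)|$ for semistable $E$. As observed in [C], this gives the full support property. Continuity follows from (T3). ∎

**Proof of Theorem A(1)–(3).** Fix $t\in U(M)$ with $M$ large, and let $\sigma_H$ be the induced stability condition on $X$. A complex on $X$ is a sheaf exactly when its push-forward is, and the two then have the same subsheaves. So Proposition 7.1 holds on $X$.

(3) By Grothendieck–Riemann–Roch,
$$Z_H(E)=-\int_X\operatorname{ch}(E)\operatorname{td}(X)\,e^{zH}\prod_j(1+T_jH).$$
Take the finitely many polynomials $\operatorname{Im}(Z_H(F)\overline{Z_H(v)})$, where $F\in\mathfrak F$ is a sheaf on $X$.

(2) Take $M$ so large that (5.3) holds for all $H\in S$ and all classes in $\mathfrak F$. Gieseker semistable sheaves lie in $\mathfrak B$, and saturated subsheaves outside $\mathfrak F$ have slope less than $\mu_H(v)$. Now apply Proposition 7.1.

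(1) Let $H_0\in K$. By (5.2), there are a neighbourhood of $H_0$ and a threshold for $M$ with the following property. For $H$ in that neighbourhood and $F\in\mathfrak F$ with $\mu_{H_0}(F)\ne\mu_{H_0}(v)$, the number $\vartheta_{H,t}(F)$ has the sign of $\mu_{H_0}(F)-\mu_{H_0}(v)$. Finitely many such neighbourhoods cover $K$, so one $M$ suffices.

Twisted semistable sheaves are $\mu_{H_0}$-semistable, so they lie in $\mathfrak B$. Saturated subsheaves of members of $\mathfrak B$ with $\mu_{H_0}(F)\ge\mu_{H_0}(v)$ lie in $\mathfrak F$. By (7.2), the criterion of Proposition 7.1 is therefore exactly $(H_0,H,\beta)$-twisted (semi)stability. ∎

## 9. Projectivity

By (T6), $M_{\sigma_H}(v)$ exists and is proper. We map it injectively to a projective moduli space of quiver representations. The method adapts those of Álvarez-Cónsul–King [AK] and Greb–Ross–Toma [GRT].

**Step 1: choice of $\mathfrak F$.** Let $q:Y=(\mathbb P^1)^N\to\mathbf P$ be the finite flat quotient by the symmetric groups. Choose rational numbers $0<b_0<b_1$ such that all coefficients of $q^*H$, for $H\in K$, lie in $(b_0,b_1)$. For $x\in\{b_0,b_1\}^N$ let $L_x$ be the $\mathbb Q$-line bundle $\mathcal O(x_1,\dots,x_N)$.

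The classes $e^{L_x}$ form a basis of $H^*(Y,\mathbb Q)$, and $e^{q^*H}$ has positive coordinates in it. Both facts can be checked one factor at a time. Fix $\delta>0$ such that every class within $\delta$ of some $e^{q^*H}$ has all coordinates at least $\delta$.

Let $\mathfrak F_B$ consist of the nonzero saturated $F\subset E\in\mathfrak B$ with $\mu_{L_x}(q^*F)\ge-B$ for some $x$. The sheaves $q^*F$ are bounded by Grothendieck's lemma [HL, Lemma 1.7.9]. Since $F$ is a summand of $q_*q^*F$, the family $\mathfrak F_B$ is bounded.

For a pure sheaf of dimension $d$ and multiplicity $r$, the Le Potier–Simpson estimate [HL, Corollary 3.3.8] gives
$$d!\,h^0(F(k))\le(r-1)\,[\mu^{\max}(F)+k+C_r]_+^d+[\mu(F)+k+C_r]_+^d.$$
Apply it on $Y$, to very ample multiples of the $L_x$. Given $B'$, take $B$ large. Then for all large divisible $k$, every nonzero $F\subset E\in\mathfrak B$ whose saturation is not in $\mathfrak F_B$ satisfies
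$$h^0(q^*F\otimes L_x^k)\le\frac{k^d}{d!}\,L_x^d\cdot[q^*F]-B'k^{d-1}\qquad\text{for all }x.\tag{9.1}$$
Here $[\,\cdot\,]$ is the support cycle. We take $\mathfrak F=\mathfrak F_B$, with $B$ also large enough for §7. The constant $B'$ is fixed in Step 4, and depends only on $v$, $K$ and $\delta$.

**Step 2: replacing $\vartheta$.** Regard $\lambda\in V=\bigoplus_{e\le d}H^{2e}(\mathbf P,\mathbb R)$ as the linear form $\int\lambda\operatorname{ch}(\cdot)\operatorname{td}(\mathbf P)$. Thus $\vartheta=\sum\nu_eH^e$. Degrees below are complex degrees. Let
$$\mathcal C=\{\lambda\in V:\ \lambda(v)=0,\ \ \operatorname{sign}\lambda(F)=\operatorname{sign}\vartheta(F)\text{ for all }F\in\mathfrak F\}.$$
This is one of finitely many relatively open rational polyhedral cones.

Hoffman's bound [Ho] says that the distance to a nonempty polyhedron is at most a constant times the violation of its defining conditions. So for $1\le e<d$ there is $\lambda_e\in\overline{\mathcal C}$ with no components of degree less than $e$ and
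$$|\lambda_e-\vartheta|=O(\nu_{e-1})=o(\nu_e).$$
Put $\lambda_0=\vartheta\in\mathcal C$. Divide each $\lambda_e$ by $e!\,\nu_e$, and perturb it to a rational class satisfying the same cone and vanishing conditions.

Now $\lambda_e$ has degree-$e$ component $H^e/e!+o(1)$. By (7.1), for $M\gg0$ the class $\lambda_{d-1}$ is bounded in terms of $v$ and $K$ alone. For every $k>0$,
$$\lambda^{(k)}=\sum_{e<d}k^e\lambda_e\in\mathcal C.$$

**Step 3: positive weights.** Fix $H$ and $t$, with $M\gg0$, and a rational class $H'$ close to $H$. Let $k$ and $l\ge k^2$ be large and divisible, and put $\varepsilon=(k/l)^d$. Let $w\in H^*(Y,\mathbb Q)$ agree with
$$q^*\big((\lambda^{(k)}+\varepsilon e^{lH'})\operatorname{td}(\mathbf P)\big)\big/\operatorname{td}(Y)$$
in degrees at most $d$, and with $e^{kq^*H'}$ in higher degrees. For large $k$, the class $\sum_ek^{-e}w_e$ is within $\delta$ of $e^{q^*H}$. Hence $w=\sum_x\kappa_xe^{kL_x}$ with rational $\kappa_x\ge\delta$. Moreover,
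$$w_d=\frac{k^d}{d!}\,q^*H'^d+O(k^{d-1}),\tag{9.2}$$
where, for large $k$, the implied constant depends only on $v$ and $K$.

Let $G_x=q_*L_x^k$, a vector bundle on $\mathbf P$. Define
$$\Theta(F)=\sum_x\kappa_x\,h^0(F\otimes G_x)-\varepsilon\deg(q)\,\chi(F(lH')).$$
Take $k$ so large that $F\otimes G_x$ is $0$-regular for all $F\in\mathfrak F$. This includes the members of $\mathfrak B$. For such $F$, the evaluation $H^0(F\otimes G_x)\otimes G_x^\vee\to F$ is surjective, and Riemann–Roch gives
$$\Theta(F)=\deg(q)\,\lambda^{(k)}(F).\tag{9.3}$$

**Step 4: subsheaves.** Fix $k$. For $E\in\mathfrak B$ and subspaces $W_x\subset H^0(E\otimes G_x)$, consider the map $\bigoplus_xW_x\otimes G_x^\vee\to E$. The images $F$ and the kernels form bounded families. Take $l$ so large that their twists by $lH'$ are globally generated with no higher cohomology. As $l\to\infty$, the number $\varepsilon\chi(F(lH'))$ tends to $k^dH'^d\cdot[F]/d!$, uniformly in $F$.

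Let $E$ be semistable, let $F\ne0$ be such an image, and let $\bar F$ be its saturation. There are three cases.

- If $\bar F\notin\mathfrak F$, then (9.1) and (9.2) give $\Theta(F)\le(C-\delta B')k^{d-1}+1$ for large $l$. Here $C$ depends only on $v$ and $K$. We fix $B'>(C+1)/\delta$, so that $\Theta(F)<0$.
- If $F=\bar F\in\mathfrak F$, then by (9.3) the number $\Theta(F)$ has the sign of $\vartheta(F)\le0$.
- If $F\ne\bar F\in\mathfrak F$, then $h^0(F\otimes G_x)<h^0(\bar F\otimes G_x)$, while $[F]=[\bar F]$. So $\Theta(F)\le\Theta(\bar F)-\delta/2<0$ for large $l$.

Thus $\Theta(F)\le0$. By Proposition 7.1, equality holds exactly when $F$ is a subobject of $E$ in $\mathcal P(\phi(E))$.

**Step 5: the quiver.** Take one vertex for each $x$, and a sink $\infty$. The arrows $x\to\infty$ are a basis of $H^0(G_x^\vee(lH'))$. A sheaf $E$ gives the representation
$$\Phi(E)=\big((H^0(E\otimes G_x))_x,\ H^0(E(lH'))\big).$$
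Give a representation $W$ the weight $\sum\kappa_x\dim W_x-\varepsilon\deg(q)\dim W_\infty$.

For semistable $E$ of class $v$, the weight of $\Phi(E)$ is zero by (9.3). Let $W$ be a subrepresentation, and let $F$ be the subsheaf generated by the $W_x$. Then $W_x\subset H^0(F\otimes G_x)$ and $W_\infty\supset H^0(F(lH'))$. So the weight of $W$ is at most $\Theta(F)\le0$. It is zero exactly when $W=\Phi(F)$ for a subobject $F$ of $E$ in $\mathcal P(\phi(E))$.

Hence $\Phi(E)$ is semistable in King's sense [K], and it is polystable if $E$ is. Moreover, $\Phi(E)$ determines $E$. Indeed, it determines the global sections of the kernel of the surjection
$$\bigoplus_xH^0(E\otimes G_x)\otimes G_x^\vee(lH')\to E(lH'),$$
and these sections generate that kernel.

Families of semistable objects of class $v$ are flat families of sheaves. By cohomology and base change, $\Phi$ is defined on such families. It therefore induces a morphism from $M_{\sigma_H}(v)$ to King's moduli space, which is projective because the quiver has no oriented cycles. This morphism is proper and injective on closed points, so it is finite. Hence $M_{\sigma_H}(v)$ is a projective scheme. This completes the proof of Theorem A. ∎

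## References

- [AK] L. Álvarez-Cónsul, A. King, *A functorial construction of moduli of sheaves*, Invent. Math. 168 (2007).
- [B] T. Bridgeland, *Stability conditions on triangulated categories*, Ann. of Math. 166 (2007).
- [BM] A. Bertram, C. Martinez, *Change of polarization for moduli of sheaves on surfaces as Bridgeland wall-crossing*, arXiv:1505.07091.
- [BMS] A. Bayer, E. Macrì, P. Stellari, *The space of stability conditions on abelian threefolds, and on some Calabi–Yau threefolds*, Invent. Math. 206 (2016).
- [C] Cheng, *A remark on the full support property*, arXiv:2608.14540.
- [GRT] D. Greb, J. Ross, M. Toma, *Variation of Gieseker moduli spaces via quiver GIT*, arXiv:1409.7564; *Semi-continuity of stability for sheaves and variation of Gieseker moduli spaces*, arXiv:1501.04440; *A master space for moduli spaces of Gieseker-stable sheaves*, Transform. Groups 24 (2019).
- [HL] D. Huybrechts, M. Lehn, *The Geometry of Moduli Spaces of Sheaves*, 2nd ed., Cambridge, 2010.
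- [HLR] D. Halpern-Leistner, A.-A. Robotis, *The space of augmented stability conditions*, arXiv:2501.00710.
- [Ho] A. J. Hoffman, *On approximate solutions of systems of linear inequalities*, J. Res. Nat. Bur. Standards 49 (1952).
- [I] A. Ikeda, *Mass growth of objects and categorical entropy*, Nagoya Math. J. 244 (2021).
- [JM] M. Jardim, A. Maciocia, *Walls and asymptotics for Bridgeland stability conditions on 3-folds*, Épijournal Géom. Algébrique 6 (2022).
- [K] A. King, *Moduli of representations of finite-dimensional algebras*, Quart. J. Math. 45 (1994).
- [L1] C. Li, *A remark on stability conditions on smooth projective varieties*, arXiv:2601.22994.
- [L2] C. Li, *A real reduction of the manifold of Bridgeland stability conditions*, arXiv:2506.21995.
- [L+] C. Li, Z. Liu, Z. Liu, E. Macrì, A. Perry, P. Stellari, X. Zhao, *Stability conditions and moduli spaces on projective families*, arXiv:2607.28411.
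- [Liu] Y. Liu, *Stability conditions on product varieties*, J. Reine Angew. Math. 770 (2021).
- [MW] K. Matsuki, R. Wentworth, *Mumford–Thaddeus principle on the moduli space of vector bundles on an algebraic surface*, Internat. J. Math. 8 (1997).
- [P] A. Polishchuk, *Constant families of t-structures on derived categories of coherent sheaves*, Mosc. Math. J. 7 (2007).
- [PRT] M. Pavel, J. Ross, M. Toma, *Uniform boundedness of semistable pure sheaves on projective manifolds*, arXiv:2403.12855.
- [S] A. Schmitt, *Walls for Gieseker semistability and the Mumford–Thaddeus principle for moduli spaces of sheaves over higher dimensional bases*, arXiv:math/9905110.
- [X] C. Xu, *Bridgeland stability and Gieseker stability I: Limit stability*, arXiv:2610.37032.
- [Y] K. Yoshioka, *Wall crossing of the moduli spaces of perverse coherent sheaves on a blow-up*, arXiv:1411.4955.
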